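\documentclass[11pt, letterpaper, oneside]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\li}{\ensuremath{L_{\infty}}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\vect}{\mathfrak X}
\newcommand{\lie}{\mathcal L}
\newcommand{\pdiff}[2]{\frac{\partial #1}{\partial #2}}

\begin{document}

\title[Non-integrable $L_\infty$-algebras]{Non-integrable $L_{\infty}$-algebras and universality of the Jacobi identity}
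\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We encode an arbitrary polynomial system of partial differential equations in an action of a three-dimensional Lie algebra, and show that a solution can be recovered from any Poisson structure sharing a certain finite jet with the dual of the transformation Lie algebroid. It follows that Lie's third theorem fails for finite-dimensional $\ZZ$-graded $\li$-algebras, even locally and up to quasi-isomorphism. We also deduce that Borel's lemma fails for Poisson structures, both at a point and in a deformation parameter, and that it is undecidable whether a finite jet extends to a formal Poisson structure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Given a $Q$-manifold and a zero of its homological vector field, the Taylor expansion at that point is an $\li$-algebra. In this way a Lie group has a Lie algebra, a Lie groupoid with a chosen object has an $\li$-algebra in degrees $0$ and $1$, and a Lie $n$-groupoid with a chosen object has one in degrees $1-n,\dots,1$. The integration problem asks whether every finite-dimensional $\li$-algebra comes from some smooth object of this kind.

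Mehta and Zambon \cite{MZ} showed that extensions of $\li$-algebras are the same thing as formal $\li$-actions, and they proposed to integrate an extension by integrating the action. For $\li$-algebras in non-positive degrees, integration is now well understood: building on work of Getzler \cite{Ge} and Henriques \cite{He}, Rogers and Wolfson \cite{RW} proved Lie's third theorem with finite-dimensional Lie $\infty$-groups. A smooth Lie algebroid need not come from a Lie groupoid \cite{AM,CF}, but the obstruction disappears if local or stacky groupoids are allowed \cite{CF,TZ}, and local integration extends to smooth $NQ$-manifolds \cite{SS}. These results do not cover an $\li$-algebra with elements of degree $1$, whose homological vector field is only a formal power series. One might expect this to be harmless, since by Borel's lemma every power series is the Taylor series of a smooth function.

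In this note we show that Lie's third theorem is false in this generality. We construct a semidirect product of a three-dimensional Lie algebra and an abelian $\li$-algebra which is not quasi-isomorphic to the Taylor expansion of \emph{any} finite-dimensional $Q$-manifold (Theorem \ref{thm:lie3}). It therefore has no integration by a Lie groupoid or Lie $n$-groupoid, local or global.

The reason is a universality property of the Jacobi identity, which is our main result (Proposition \ref{prop:action} and Theorem \ref{thm:main}). To every polynomial system of partial differential equations we associate a three-dimensional Lie algebra, and to every solution an action of it. The encoding is stable: any Poisson structure that shares a certain finite jet with the dual of the transformation Lie algebroid determines a solution of the same system. The pathologies of differential equations thus reappear among actions, Lie algebroids and Poisson structures. This is a differential counterpart of the universality theorems of Mn\"ev \cite{Mn} and Vakil \cite{Vak}.

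The other applications concern Poisson geometry (\S\ref{sec:poisson}). Cannas da Silva and Weinstein \cite{CW} asked whether Borel's lemma has an analogue for formal Poisson structures. We show that it does not, whether ``formal'' refers to the coordinates or to a deformation parameter. We also show that no algorithm decides whether a finite jet extends to a formal Poisson structure.

\medskip
\noindent\textbf{Conventions:} We use the grading of \cite{MZ}, in which the $k$-th multibracket has degree $2-k$. Elements of $\g$ of degree $j$ thus correspond to coordinates of degree $1-j$ on $\g[1]$. Graded manifolds are finite-dimensional and $\ZZ$-graded. Their functions are smooth in the coordinates of degree $0$ and may be formal power series in the others. Two tensor fields \emph{agree to order $k$ along} a set if they have the same $k$-jet at each of its points.

\section{Review: formal and smooth \texorpdfstring{$Q$}{Q}-manifolds}\label{sec:review}

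In this section we formulate a necessary condition for integrability and relate it to Poisson structures.

An $\li$-algebra structure on a finite-dimensional graded vector space $\g$ amounts to a formal homological vector field $Q_{\g[1]}$ on $\g[1]$ with no constant term (see \cite[\S 2]{MZ}). If $(\cM,Q)$ is a $Q$-manifold and $Q$ vanishes at a point of the body, then the Taylor series of $Q$ at that point defines an $\li$-algebra up to isomorphism. We call it a \emph{tangent $\li$-algebra} of $\cM$.

\begin{defi}\label{def:realizable}
A finite-dimensional $\li$-algebra is \emph{realizable} if it is quasi-isomorphic to a tangent $\li$-algebra of some $Q$-manifold.
\end{defi}

A Lie $n$-groupoid differentiates to a $Q$-manifold, which depends only on its germ along the units \cite{CdH}. We say that it \emph{integrates} $\g$ if $\g$ is quasi-isomorphic to a tangent $\li$-algebra of this $Q$-manifold. Realizability is therefore necessary for integrability, and the same holds for any other class of objects that differentiate to $Q$-manifolds.

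$Q$-manifolds with coordinates of degrees $0$ and $1$ are Lie algebroids \cite{Vai}, and a Lie algebroid structure on $A$ is equivalent to a fiberwise linear Poisson structure on $A^*$. The same formulas associate a formal Poisson structure $\pi_\g$ to every finite-dimensional $\li$-algebra $\g$ concentrated in degrees $0$ and $1$. The $k$-jet of $\pi_\g$ is determined by the multibrackets with at most $k+1$ entries.

\begin{lemma}\label{lemma:reduction}
Let $\g$ be a finite-dimensional $\li$-algebra in degrees $0$ and $1$ whose $1$-bracket vanishes. If $\g$ is realizable, then $\pi_\g$ is the Taylor series of a smooth Poisson structure defined near the origin.
\end{lemma}
\begin{proof}
Every $\li$-algebra is isomorphic to the direct sum of a minimal one and a linear contractible one, and a quasi-isomorphism of minimal $\li$-algebras is an isomorphism \cite[\S 4.5]{K}. Hence, if $\g$ is realized by $(\cM,Q)$, there are formal coordinates $(\eta,a,b)$ at the chosen point such that $Q\eta=Q_{\g[1]}\eta$, $Qa=b$ and $Qb=0$.

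By Borel's lemma, applied to each coefficient, there are functions $\eta',a'$ on $\cM$ with Taylor series $\eta,a$. Put $b':=Qa'$. Then $(\eta',a',b')$ is a coordinate system near the point, and $Q$ is tangent to the submanifold $a'=b'=0$. This submanifold has coordinates of degrees $0$ and $1$, and its homological vector field has Taylor series $Q_{\g[1]}$. It is thus a smooth Lie algebroid, and its dual carries the required Poisson structure.
\end{proof}

We will use the following special case. Let $\s$ be a Lie algebra, and let $\phi\colon\s\to\vect(M)$ be a linear map. Viewing elements of $\s$ as linear functions on $\s^*$, we define a bivector field on $M\times\s^*$ by
\begin{equation}\label{eq:dual}
\{f,g\}=0,\qquad \{a,f\}=\phi(a)f,\qquad \{a,b\}=[a,b]
\end{equation}
for $f,g\in C^\infty(M)$ and $a,b\in\s$. It is Poisson if and only if $\phi$ is an action, in which case it is dual to the transformation Lie algebroid.

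\section{An alternative description of differential equations}\label{sec:config}

The purpose of this section is to rewrite a system of differential equations in terms of points moving in the projective plane. The resulting conditions only say that certain points are collinear, or that a point moves in the direction of another one. They contain no coefficients that could be perturbed, and this will be the source of stability in \S\ref{sec:action}.

Fix integers $1\le m\le n$ and $l\geq 1$. We write $x=(x_1,\dots,x_n)$, $u=(u_1,\dots,u_l)$ and $\partial_i=\partial/\partial x_i$.

\begin{defi}\label{def:system}
A \emph{polynomial system} $\cE$ is a finite list of equations
\begin{equation}\label{eq:system}
\partial_i\big(f(x,u(x))\big)=g(x,u(x)),\qquad 1\le i\le m,\quad f,g\in\ZZ[x,u],
\end{equation}
for an unknown map $u$. The variables $x_{m+1},\dots,x_n$ are called \emph{parameters}.
\end{defi}

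The choice $f=0$ gives an algebraic equation. Hence any finite system that is polynomial, with rational coefficients, in $x$, $u$ and the derivatives of $u$ takes this form once the derivatives are named as new unknowns. We always include in $\cE$ the trivial equations $\partial_ix_j=0$, for $i\le m$ and $j\ne i$.

The next lemma is a form of von Staudt's constructions, which also underlie \cite{Mn}, arranged so that no step degenerates. Angle brackets denote the linear span over the ring under consideration.

\begin{lemma}\label{lemma:staudt}
There are vectors $L_a\in\ZZ[x,u]^3$, indexed by a finite set $I=\{1,2,\dots\}$ and each having an entry equal to $1$, and a set $\cC$ of triples $(c;a,b)$ of distinct indices with $a,b<c$, such that the following hold.
\begin{enumerate}
\item $L_1,\dots,L_4$ are $(1,0,0)$, $(0,1,0)$, $(0,0,1)$, $(1,1,1)$.
\item The next $n+l$ vectors are the $(1,x_j,0)$ and the $(1,u_j,0)$. For these \emph{coordinate indices} $c$, we have $(c;1,2)\in\cC$.
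\item For every later index $c$ there are triples $(c;a,b),(c;a',b')\in\cC$ such that $\langle L_a,L_b\rangle\cap\langle L_{a'},L_{b'}\rangle=\langle L_c\rangle$ over every commutative $\ZZ[x,u]$-algebra. There are no other triples in $\cC$.
\item For every equation \eqref{eq:system} of $\cE$, the vectors $(1,x_i,f)$ and $(0,1,g)$ occur among the $L_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
We regard $(1,f,g)$ as the point $[f,g]$ of the affine plane, $(0,1,g)$ as the direction of slope $g$, and $L_3$ as the vertical direction. Starting from the vectors in (1) and (2), we enlarge the list by two operations.

The first takes two points and two directions whose determinant is $\pm1$, and adjoins the intersection point of the corresponding lines. It applies to a vertical line and a line of any slope, and to lines of slopes $0$ and $1$. The second takes the point $[1,g]$ and adjoins the slope $g$, which spans $\langle L_1,(1,1,g)\rangle\cap\langle L_2,L_3\rangle$. Both operations satisfy (3). The second one produces the slope $1$ from $L_4$.

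Let $\Sigma$ be the set of polynomials $f$ such that $[f,0]$ can be constructed. Using horizontal lines, vertical lines and the diagonal, we see that $[f,g]$ can be constructed if and only if $f,g\in\Sigma$. In particular, every slope $g\in\Sigma$ is available. The line through $[0,h]$ of slope $g$ meets the vertical through $[f,0]$ at $[f,fg+h]$, so $\Sigma$ is closed under $(f,g,h)\mapsto fg+h$. The line through $[0,1]$ of slope $1$ meets the horizontal axis at $[-1,0]$. Since $\Sigma$ also contains $0$, $1$, the $x_j$ and the $u_j$, it is all of $\ZZ[x,u]$. Hence (4) can be achieved in finitely many steps.
\end{proof}

We fix such a list. Let $\cD$ be the set consisting of the following triples $r=(i;a,b)$, each equipped with a constant $\kappa_r$:
\begin{itemize}
\item the triples $(i;a,a)$ with $i\le m$ and $a\le4$, with $\kappa_r=0$;
\item for each equation \eqref{eq:system}, a triple such that $L_a=(1,x_i,f)$ and $L_b=(0,1,g)$, with $\kappa_r=1$.
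\end{itemize}
After substituting a map $u(x)$ into the $L_a$, the system $\cE$ reads
\begin{equation}\label{eq:moving}
\partial_iL_a=\kappa_rL_b\qquad\text{for all }r=(i;a,b)\in\cD.
\end{equation}

Now we go in the opposite direction. Let $\cO$ be either the ring of smooth functions on a manifold or a ring of real formal power series. In the second case, pointwise conditions refer to the origin. A family $\ell=(\ell_a)_{a\in I}$ in $\cO^3$ is \emph{admissible} if, at every point, no $\ell_a$ vanishes, any three of $\ell_1,\dots,\ell_4$ are independent, and $\ell_2,\ell_3,\ell_c$ are independent for each coordinate index $c$.

For such a family there is $G\in GL_3(\cO)$, unique up to a unit, such that $G\ell_a$ is a unit multiple of $L_a$ for $a\le4$. For each coordinate index $c$, we divide the second entry of $G\ell_c$ by the first. This gives elements
\[
x'_1,\dots,x'_n,\;u'_1,\dots,u'_l\in\cO,
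\]
which we call the \emph{invariants} of $\ell$. The family $L(x,u)$ is admissible, with invariants $x,u$.

If $e$ is a vector field, an \emph{operator with symbol $e$} is a map $\nabla=e+\Gamma\colon\cO^3\to\cO^3$, where $\Gamma$ is a matrix over $\cO$.

\begin{lemma}\label{lemma:decode}
Let $\ell$ be an admissible family with invariants $x',u'$.
\begin{enumerate}
\item Let $\nabla$ be an operator with symbol $e$. If $\nabla\ell_a\in\langle\ell_a\rangle$ for all $a$, then $e(x')=0$ and $e(u')=0$. If the hypothesis holds at a single point, then so does the conclusion.
\item Let $\nabla_1,\dots,\nabla_m$ be operators with symbols $e_1,\dots,e_m$. Suppose that $\ell_c\in\langle\ell_a,\ell_b\rangle$ for all $(c;a,b)\in\cC$, and that $\nabla_i\ell_a\in\langle\ell_a,\ell_b\rangle$ for all $(i;a,b)\in\cD$. Then, for every equation \eqref{eq:system} of $\cE$,
\begin{equation}\label{eq:decoded}
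e_i\big(f(x',u')\big)=g(x',u')\,e_i(x'_i).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The invariants are rational functions of $\ell$ that are unchanged by the action of $GL_3(\RR)\times(\RR^\times)^I$. The hypothesis says that $e(\ell_a)=-\Gamma\ell_a+h_a\ell_a$ for some scalars $h_a$, so $e(\ell)$ is an infinitesimal transformation of this group.

(2) Applying $G$ and conjugating the $\nabla_i$, we may assume that $\ell_a$ is a unit multiple of $L_a$ for $a\le4$. For a coordinate index $c$, the condition $\ell_c\in\langle\ell_1,\ell_2\rangle$ shows that $\ell_c$ is a unit multiple of $L_c(x',u')$. The same follows for all $c$ by induction, using Lemma \ref{lemma:staudt}(3). The hypotheses are unaffected by rescaling, so we may assume $\ell=L(x',u')$.

Write $\nabla_i=e_i+\Gamma_i$. The triples $(i;a,a)$ show that $L_1,\dots,L_4$ are eigenvectors of $\Gamma_i$, so $\Gamma_i$ is scalar. The triple attached to \eqref{eq:system} then gives
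\[
\big(0,e_i(x'_i),e_i(f)\big)\in\big\langle(1,x'_i,f),(0,1,g)\big\rangle,
\]
with $f$ and $g$ evaluated at $(x',u')$. This is \eqref{eq:decoded}.
\end{proof}

\section{Actions associated to differential equations}\label{sec:action}

Let $\cE$ be a polynomial system, and let $u\colon U\to\RR^l$ be a smooth map on an open subset of $\RR^n$. We do not assume that $u$ is a solution. We substitute $u$ into the vectors $L_a$.

\subsection{An invariant ideal}
We introduce variables $y_1,y_2,y_3$ and $\xi_1,\dots,\xi_m$, together with \emph{markers}
\[
\theta,\qquad \alpha_a,\ \beta_a\ \ (a\in I),\qquad \gamma_i\ \ (1\le i\le m),\qquad \delta_r\ \ (r\in\cD).
\]
Let $R$ be the polynomial ring in all these variables over $C^\infty(U)$. We grade it by the free abelian group $\Lambda_0$ having one basis element $\deg y$ shared by the $y_j$, one basis element $\deg\xi$ shared by the $\xi_i$, and one basis element for each marker. This grading is auxiliary, and all variables commute. We identify vectors with three entries with linear forms in $y$.

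For $r=(i;a,b)\in\cD$, put $\mu_r:=\delta_r\beta_b\prod_{j\ne i}\gamma_j$. The following homogeneous elements of $R$ will be called the \emph{generators}:
\begin{align*}
A_a&=\alpha_aL_a, & B_a&=\theta\beta_aL_a, & C_i&=\theta\gamma_i\xi_i,\\
D_r&=\mu_rL_a\quad\text{for }r=(i;a,b), & V_{ai}&=\theta\alpha_a\xi_i, & W&=\theta^2.
\end{align*}
They satisfy the following \emph{relations}, for $a\in I$, for $r=(i;a,b)\in\cD$ and for $(c;a,b)\in\cC$, respectively:
\begin{align}
0&=\alpha_aB_a-\theta\beta_aA_a,\label{eq:r1}\\
0&=\alpha_aD_r-\mu_rA_a,\label{eq:r2}\\
0&=\alpha_a\alpha_bA_c-\lambda\,\alpha_b\alpha_cA_a-\lambda'\alpha_a\alpha_cA_b.\label{eq:r3}
\end{align}
Here $\lambda,\lambda'\in\ZZ[x,u]$ are such that $L_c=\lambda L_a+\lambda'L_b$.

Consider the derivation $X:=\theta\sum_{i\le m}\xi_i\partial_i$ of $R$. It annihilates $C_i$, $V_{ai}$ and $W$, and
\begin{equation}\label{eq:XAB}
X(A_a)=\sum_i(\partial_iL_a)V_{ai},\qquad X(B_a)=\Big(\beta_a\sum_i\xi_i\partial_iL_a\Big)W.
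\end{equation}
For $r=(i;a,b)$, the identity
\begin{equation}\label{eq:XD}
X(D_r)=\kappa_r\frac{\mu_r}{\beta_b}\,\xi_iB_b+\sum_{j\ne i}\frac{\mu_r}{\gamma_j}(\partial_jL_a)\,C_j
\end{equation}
holds if and only if $\partial_iL_a=\kappa_rL_b$, since the difference of the two sides is $\theta\mu_r\xi_i(\partial_iL_a-\kappa_rL_b)$.

We write these identities in a uniform way. Let $J$ be a set with one element for each generator and one for each relation. If $\nu\in J$ is a generator, let $H_\nu$ be that generator and $d_\nu$ its degree. If $\nu$ is a relation whose terms have degree $d$, put $H_\nu:=0$ and $d_\nu:=d-\deg(\theta\xi)$. In the latter case the $\xi$-component of $d_\nu$ is negative, so \emph{no nonzero polynomial has degree $d_\nu$}. All of the identities above now take the form
\begin{equation}\label{eq:uniform}
X(H_\nu)=\sum_{\rho\in J}K_{\nu\rho}H_\rho\qquad(\nu\in J),
\end{equation}
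where $K_{\nu\rho}\in R$ has degree $d_\nu-d_\rho+\deg(\theta\xi)$. The coefficients are those displayed in \eqref{eq:r1}--\eqref{eq:XD}, and all others are zero. By \eqref{eq:moving}, the identities \eqref{eq:uniform} hold if and only if $u$ solves $\cE$.

\subsection{The action}
We adjoin variables $v_\nu$ $(\nu\in J)$, $q$ and $\zeta$. Let $\RR^N$ be the space whose coordinates are the $y_j$, the $\xi_i$, the markers and these new variables. We will need two further variables $p_1,p_2$. We extend the grading to $\Lambda:=\Lambda_0\oplus\ZZ\omega\oplus\ZZ\eta\oplus\ZZ\sigma$ by
\begin{gather*}
\deg v_\nu=\omega-d_\nu,\qquad \deg q=\eta,\qquad \deg\zeta=\sigma,\\
\deg p_1=\deg(\theta\xi),\qquad \deg p_2=\omega-\eta.
\end{gather*}
The coordinates of $\RR^N$, together with $p_1$ and $p_2$, are collectively denoted by $z$.

Choose a homomorphism $w\colon\Lambda\to\ZZ$, the \emph{weight}, which is positive on every $z$-variable and satisfies the following condition:
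\begin{itemize}
\item[$(*)$] a monomial in $z$ that has the same weight as a product of at most two $z$-variables also has the same $\Lambda$-degree.
\end{itemize}
To find $w$, start with a real-valued homomorphism whose values on the basis are positive and rationally independent, with $w(\omega)$ large. For all nearby homomorphisms, $(*)$ only concerns monomials of bounded length, so it follows from the nonvanishing of $w$ on a fixed finite subset of $\Lambda\setminus\{0\}$. We may therefore perturb to rational values and clear denominators.

Let $\s$ be the solvable Lie algebra with basis $t,p_1,p_2$ and brackets
\[
[t,p_j]=w(p_j)\,p_j,\qquad [p_1,p_2]=0.
\]
Let $E:=\sum w(z)\,z\,\partial/\partial z$ be the weighted Euler vector field. We use the same letter on $U\times\RR^N$, where the terms in $p_1,p_2$ are omitted. Put $H:=\sum_\nu H_\nu v_\nu$, and define a linear map $\phi_u\colon\s\to\vect(U\times\RR^N)$ by
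\begin{equation}\label{eq:action}
\phi_u(t)=E,\qquad \phi_u(p_1)=X-\sum_{\nu,\rho}K_{\nu\rho}\,v_\nu\pdiff{}{v_\rho},\qquad \phi_u(p_2)=H\pdiff{}{q}.
\end{equation}
These vector fields vanish on $U\times\{0\}$. Their coefficients are integer polynomials in $x$, $z$, $u$ and the first derivatives of $u$, so the definition also makes sense when $u$ is a formal power series. Notice that $\s$ and $N$ do not depend on $u$.

\begin{prop}\label{prop:action}
The map $\phi_u$ is an action of $\s$ if and only if $u$ solves $\cE$. The same holds for formal power series.
\end{prop}
\begin{proof}
The vector field $\phi_u(p_j)$ has $\Lambda$-degree $\deg p_j$, so $[E,\phi_u(p_j)]=w(p_j)\phi_u(p_j)$. The remaining bracket is
\[
[\phi_u(p_1),\phi_u(p_2)]=\sum_\nu\Big(X(H_\nu)-\sum_\rho K_{\nu\rho}H_\rho\Big)v_\nu\pdiff{}{q},
\]
which vanishes exactly when \eqref{eq:uniform} holds.
\end{proof}

We denote by $\pi_u$ the bivector field \eqref{eq:dual} on $U\times\RR^N\times\s^*$ associated to $\phi_u$. The coordinates on this space are $s:=(t,x)$ and $z$. We identify subsets of $U$ with subsets of $\{t=0,\,z=0\}$. The vector field $\{t,\cdot\}$ equals $E$, and $\lie_E\pi_u=0$.

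\subsection{Homogeneous Poisson structures}
Let $\cO$ be the ring of smooth functions on an open set $S$ of $s$-space, or the ring of formal power series in $s$. A multivector field whose coefficients lie in $\cO[z]$ is called \emph{homogeneous} if it is invariant under $E$. By $(*)$, a homogeneous vector field preserves $\Lambda$-degrees, and the bracket of a homogeneous bivector field adds them.

Let $R'$ be defined like $R$, with $\cO$ in place of $C^\infty(U)$. By looking at the $\omega$-, $\eta$- and $\sigma$-components of degrees, we see that an element of $\cO[z]$ whose degree lies in
\begin{equation}\label{eq:cosets}
\left.\begin{array}{l}\Lambda_0\\ \Lambda_0+\eta\\ \Lambda_0+\omega-\eta\\ \Lambda_0+\omega\end{array}\right\}
\text{ is an $R'[p_1]$-linear combination of }
\left\{\begin{array}{l}1\\ q\\ p_2\\ \text{the }v_\nu\text{ and }p_2q.\end{array}\right.
\end{equation}
In particular, for any homogeneous bivector field $\pi$ we have
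\[
\{p_2,q\}\equiv\sum_\nu G_\nu v_\nu\pmod{p_2q},
\]
where $G_\nu\in R'[p_1]$ has degree $d_\nu$. If $\nu$ is a relation, then $G_\nu=0$. If $\nu$ is the generator $A_a$, then $G_\nu=\alpha_a\ell_a$ for some $\ell_a\in\cO^3$. When the family $\ell$ is admissible, we call $\pi$ \emph{admissible}, and we call $x',u'\in\cO$ the \emph{invariants} of $\pi$. The invariants of $\pi_u$ are $x$ and $u$.

\begin{lemma}\label{lemma:symmetry}
Let $\pi$ be an admissible homogeneous bivector field. Let $Y$ be a homogeneous vector field, and let $e$ be its restriction to $\cO$.
\begin{enumerate}
\item If $\lie_Y\pi$ vanishes on the fiber $\{s=s_0\}$, then $e(x')$ and $e(u')$ vanish at $s_0$.
\item If $\pi$ is Poisson and $Y=\zeta^{-1}\{\zeta,\cdot\}$, then $e(x')=0$ and $e(u')=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (2), $Y$ is indeed a homogeneous vector field, because $\zeta$ is the only variable whose degree involves $\sigma$. In both cases $Yp_2=h_1p_2$ and $Yq=h_2q$ with $h_1,h_2\in\cO$, by \eqref{eq:cosets}. We claim that
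\[
Y\{p_2,q\}\equiv(h_1+h_2)\{p_2,q\}\pmod{p_2,q}.
\]
In case (1) this holds over $s_0$, by evaluating $\lie_Y\pi$ on $(dp_2,dq)$. In case (2) it follows from the Jacobi identity for $\zeta,p_2,q$, divided by $\zeta$.

Taking the coefficient of $v_\nu$, we find that $Y(G_\nu)$ is an $R'[p_1]$-linear combination of the $G_\rho$. Let $\nu$ be the generator $A_a$. No other generator has a multiple of degree $\deg(\alpha_ay)$, so $Y(\alpha_a\ell_a)$ is a scalar multiple of $\alpha_a\ell_a$. Now $Y\alpha_a\in\cO\alpha_a$, and $Y$ acts on linear forms in $y$ as an operator with symbol $e$. The result follows from Lemma \ref{lemma:decode}(1).
\end{proof}

\begin{prop}\label{prop:homogeneous}
Let $Z\subset U$ be compact, and let $\pi$ be a homogeneous Poisson structure over a neighborhood $S$ of $Z$. Suppose that the coefficients of $\pi$, as functions of $s$, agree with those of $\pi_u$ to first order along $Z$. Then, after shrinking $S$, the functions $(t,x')$ are coordinates on $S$, and $u'=u^*(x')$ for a solution $u^*$ of $\cE$ defined near $Z$. The same holds for formal power series, with $Z=\{0\}$.
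\end{prop}
\begin{proof}
Throughout, we shrink $S$ so that the finitely many open conditions we use, which hold on $Z$, hold everywhere. In particular, $\pi$ is admissible.

By \eqref{eq:cosets}, we have $\{p_1,p_2\}=F_1p_2$ and $\{p_1,q\}=F_2q$ with $F_1,F_2\in R'[p_1]$. Hence $\{p_1,\cdot\}$ preserves the ideal $(p_1,p_2,q)$, and from now on we work modulo this ideal. The induced derivation restricts to a derivation $X'$ of $R'$ of degree $\deg(\theta\xi)$, and it sends $v_\rho$ to $-\sum_\nu K'_{\nu\rho}v_\nu$ for some $K'_{\nu\rho}\in R'$. Let $H'_\nu$ and $F$ be the classes in $R'$ of $G_\nu$ and $F_1+F_2$. The Jacobi identity for $p_1,p_2,q$ gives $\{p_1,\{p_2,q\}\}\equiv F\{p_2,q\}$, that is,
\begin{equation}\label{eq:perturbed}
X'(H'_\nu)=FH'_\nu+\sum_\rho K'_{\nu\rho}H'_\rho\qquad(\nu\in J).
\end{equation}
Over $Z$, the objects $X',H',K'$ coincide with $X,H,K$.

For degree reasons, $H'_\nu=0$ when $\nu$ is a relation, and the elements $H'_\nu$ corresponding to $A_a,B_a,C_i,D_r$ have the form
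\[
A'_a=\alpha_a\ell_a,\qquad B'_a=\theta\beta_a\ell^B_a,\qquad C'_i=\theta\gamma_i\xi'_i,\qquad D'_r=\mu_r\ell^D_r.
\]
Here $\ell^B_a$ and $\ell^D_r$ are nowhere vanishing linear forms in $y$, and $\xi'_1,\dots,\xi'_m$ is a basis of the linear forms in $\xi$. On elements not involving $\xi$, we can write $X'=\theta\sum_j\xi'_jY_j$, where the $Y_j$ are derivations of degree $0$. Let $e_j$ be the restriction of $Y_j$ to $\cO$. Then $Y_j$ multiplies each marker by a function, and it acts on linear forms in $y$ as an operator $\nabla_j$ with symbol $e_j$.

We use four kinds of equations \eqref{eq:perturbed}. In each of them the degree limits the terms that can occur, as follows, where $r=(i;a,b)$.
\[
\begin{array}{l|l|l}
\nu&\text{degree of the equation}&\text{possible }H'_\rho\\ \hline
\text{relation \eqref{eq:r1}}&\deg(\theta\alpha_a\beta_ay)&B'_a,\ A'_a\\
\text{relation \eqref{eq:r2}}&\deg(\alpha_a\mu_ry)&D'_r,\ A'_a\\
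\text{relation \eqref{eq:r3}}&\deg(\alpha_a\alpha_b\alpha_cy)&A'_c,\ A'_a,\ A'_b\\
\text{generator }D_r&\deg(\theta\mu_r\xi y)&D'_r,\ B'_b,\ C'_j\ (j\ne i)
\end{array}
\]
In the first three rows the left side of \eqref{eq:perturbed} is zero, and the coefficient of the first listed element is a monomial times a function equal to $1$ on $Z$. Therefore $\ell^B_a$ and $\ell^D_r$ are unit multiples of $\ell_a$, and $\ell_c\in\langle\ell_a,\ell_b\rangle$ for all $(c;a,b)\in\cC$. In the last row we take the coefficient of $\theta\mu_r\xi'_i$. The terms $C'_j$ do not contribute to it, so $\nabla_i\ell^D_r\in\langle\ell^D_r,\ell^B_b\rangle$. Hence $\nabla_i\ell_a\in\langle\ell_a,\ell_b\rangle$. By Lemma \ref{lemma:decode}(2), the equations \eqref{eq:decoded} hold.

The map $(t,x')$ agrees with the identity to first order along the compact set $Z$, so it is a coordinate system near $Z$. The vector field $e$ of Lemma \ref{lemma:symmetry}(2) equals $-w(\zeta)\partial_t$ on $Z$, and it annihilates $x'$ and $u'$. Thus, in the coordinates $(t,x')$, the functions $u'$ do not depend on $t$ near $Z$. Write $u'=u^*(x')$.

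For the trivial equations of $\cE$, \eqref{eq:decoded} says that $e_i(x'_j)=0$ for $j\neq i$. So $e_i$ acts on functions of $x'$ as $e_i(x'_i)\,\partial/\partial x'_i$. Since $e_i(x'_i)=1$ on $Z$, we may divide \eqref{eq:decoded} by it, and we conclude that $u^*$ solves $\cE$.
\end{proof}

\section{Normal forms}\label{sec:normal}

We keep the notation of \S\ref{sec:action}, and we remove the homogeneity assumption from Proposition \ref{prop:homogeneous}. The method is the Poincar\'e--Dulac normal form \cite{Arn}, applied to the Hamiltonian vector field of $t$. Let $k_0$ be three times the largest weight of a $z$-variable. A homogeneous vector, bivector or trivector field has polynomial degree at most $k_0$ in $z$.

The first step is to show that the zeros of the Hamiltonian vector field cannot be perturbed away. The reason is that its flow preserves the invariants $x'$.

\begin{lemma}\label{lemma:zeros}
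Let $Z\subset U$ be compact. Let $\pi$ be a Poisson structure, defined near $Z$, that agrees with $\pi_u$ to order $k$ along $Z$, where $k_0+2\le k\le\infty$. Then $\Xi:=\{t,\cdot\}$ vanishes on the graph $\{z=\psi(s)\}$ of a smooth map $\psi$, defined near $Z$, whose $k$-jet vanishes along $Z$.
\end{lemma}
\begin{proof}
Put $j:=k_0+1$, and let $\cP$ be the space of polynomial vector fields in $(s,z)$ of degree at most $j$. Write $\cP=\cP_0\oplus\cP'$, where $\cP_0$ is the kernel of $[E,\cdot]$ and $\cP'$ is the sum of the other eigenspaces. For $s_0$ near $Z$ and small $g\in\cP'$, consider the chart
\[
\Phi(s,z):=(s_0+s,z)+g(s,z).
\]
Let $\Theta(s_0,g)$ be the $\cP'$-component of the $j$-jet of $\Phi^*\Xi$ at the origin. For $s_0\in Z$, the $(j+1)$-jet of $\Xi$ at $(s_0,0)$ is that of $E$. Hence $\Theta(s_0,0)=0$, and the derivative of $\Theta$ with respect to $g$ is the invertible map $g\mapsto[g,E]$. By the implicit function theorem, $\Theta=0$ has a smooth solution $g=g(s_0)$ near $Z$, with $g=0$ on $Z$.

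Fix $s_0$ and use the corresponding chart. The $j$-jet $Y$ of $\Phi^*\Xi$ is a homogeneous vector field, so $Y(0)$ is tangent to $\{z=0\}$. Let $\pi^0$ be the homogeneous component of the $j$-jet of $\Phi^*\pi$. Taking the homogeneous component of the equation $\lie_\Xi\pi=0$, we see that the $k_0$-jet of $\lie_Y\pi^0$ at the origin is zero. Since $\lie_Y\pi^0$ is homogeneous, it vanishes on the fiber $\{s=0\}$.

For $s_0$ close to $Z$, the bivector field $\pi^0$ is admissible near $s=0$. By Lemma \ref{lemma:symmetry}(1), $Y(0)$ is annihilated by the differentials of its invariants $x'_1,\dots,x'_n$. It is also annihilated by $\Phi^*dt$, because $\Xi(t)=0$. For $s_0\in Z$, these $n+1$ covectors restrict to the basis $dx_1,\dots,dx_n,dt$ on $\{z=0\}$, so they remain a basis for $s_0$ near $Z$. Hence $Y(0)=0$.

Thus $\Xi$ vanishes at $\Phi(0)$. The constant vector fields in $\cP'$ are spanned by the $\partial/\partial z$, so $\Phi(0)$ has the form $(s_0,\psi(s_0))$. Finally, the $z$-components of the equation $\Xi(s,\psi(s))=0$ have invertible $z$-derivative along $Z$, so they determine the $k$-jet of $\psi$ there. It is zero because $\Xi$ agrees with $E$ to order $k$.
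\end{proof}

\begin{lemma}\label{lemma:normal}
There is an integer $k$, depending only on the weights, with the following property. If a Poisson structure $\pi$ agrees with $\pi_u$ to order $k$ along a compact set $Z\subset U$, then in suitable coordinates near $Z$ we have
\[
\pi=\pi^0+O(|z|^{k_0+2}),
\]
where $\pi^0$ is a homogeneous Poisson structure whose coefficients agree with those of $\pi_u$ to first order along $Z$. If $\pi$ agrees with $\pi_u$ to infinite order along $Z$, then so does $\pi^0$.
\end{lemma}
\begin{proof}
We normalize the vector field $\Xi$ of Lemma \ref{lemma:zeros} by a sequence of coordinate changes. First we replace $z$ by $z-\psi(s)$, so that $\Xi$ vanishes on $\{z=0\}$.

The linearization of $\Xi$ at $(s,0)$ is close to that of $E$. For each weight $\lambda>0$, let $\Pi_\lambda(s)$ be its spectral projection for the eigenvalues near $\lambda$, and let $z_\lambda$ be the weight $\lambda$ component of $z$. We pull back by
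\[
(s,z)\mapsto(s,0)+\sum_\lambda\Pi_\lambda(s)(0,z_\lambda).
\]
After this change, the part $\Xi_1$ of $\Xi$ that is linear in $z$ is homogeneous. In particular, it has no $\partial/\partial s$ component.

On multivector fields whose coefficients are forms of degree $j$ in $z$, let $T_j$ be the operator induced by $\lie_{\Xi_1}$ modulo terms of degree $j+1$. It is linear over the functions of $s$, it commutes with $\lie_E$, and it equals $\lie_E$ over $Z$. Hence, near $Z$, it is invertible on the sum of the nonzero eigenspaces of $\lie_E$.

Let $g$ be a vector field whose coefficients have degree $j\ge2$ in $z$. Pulling back by $\mathrm{id}+g$ changes the degree $j$ part of $\Xi$ by $-T_jg$, and leaves the lower parts unchanged. We can therefore make the parts of $\Xi$ of degrees $j=2,\dots,k_0+2$ homogeneous, one after the other, taking $g$ in the sum of the nonzero eigenspaces.

We claim that the parts of $\pi$ of degrees $j\le k_0+1$ in $z$ are now homogeneous. Suppose this holds below degree $j$, and let $\pi'_j$ be the non-homogeneous component in degree $j$. The non-homogeneous component of $\lie_\Xi\pi$ in degree $j$ is $T_j\pi'_j$. Since $\lie_\Xi\pi=0$, we obtain $\pi'_j=0$, proving the claim. Thus $\pi=\pi^0+O(|z|^{k_0+2})$ with $\pi^0$ homogeneous. The trivector field $[\pi^0,\pi^0]$ is homogeneous and $O(|z|^{k_0+1})$, so it is zero.

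We made $k_0+3$ coordinate changes. Each of them agrees with the identity along $Z$ to the order to which $\Xi$ agrees with $E$ at that stage, up to a loss bounded in terms of $k_0$. This gives the assertions about $\pi^0$ and $\pi_u$, for $k$ large enough and for infinite order.
\end{proof}

We arrive at our main result, which is a converse to Proposition \ref{prop:action}.

\begin{thm}\label{thm:main}
For every polynomial system $\cE$ there is an integer $k$ with the following property. Let $u\colon U\to\RR^l$ be a smooth map, let $Z\subset U$ be compact, and let $\pi$ be any smooth Poisson structure, defined near $Z$, that agrees with $\pi_u$ to order $k$ along $Z$. Then $\cE$ has a smooth solution $u^*$ on a neighborhood of $Z$. Moreover:
\begin{enumerate}
\item if $\pi$ agrees with $\pi_u$ to infinite order along $Z$, then $u^*$ agrees with $u$ to infinite order along $Z$;
\item if $\pi$ is real-analytic, then so is $u^*$.
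\end{enumerate}
\end{thm}
\begin{proof}
Apply Proposition \ref{prop:homogeneous} to the Poisson structure $\pi^0$ of Lemma \ref{lemma:normal}. In the situation of (1), the invariants $x',u'$ of $\pi^0$ agree with $x,u$ to infinite order along $Z$, and the claim follows from $u'=u^*(x')$. For (2), observe that $u^*$ was obtained from $\pi$ by the implicit function theorem, spectral projections, differentiation and algebraic operations, all of which preserve analyticity.
\end{proof}

The formal counterpart is simpler.

\begin{prop}\label{prop:formal}
Let $u$ be a formal power series, and let $k>k_0$. If some formal Poisson structure $\pi$ has the same $k$-jet at the origin as $\pi_u$, then $\cE$ has a formal solution.
\end{prop}
\begin{proof}
The $k$-jet of $\Xi=\{t,\cdot\}$ is $E$. By the Poincar\'e--Dulac theorem, a formal coordinate change whose $k$-jet is the identity makes $\Xi$ homogeneous. It does not alter the $k$-jet of $\pi$, since $\pi$ vanishes at the origin. If $\pi$ had a non-homogeneous component, then by $\lie_\Xi\pi=0$ its term of lowest total degree would be annihilated by $\lie_E$, which is impossible. So $\pi$ is homogeneous, and Proposition \ref{prop:homogeneous} applies.
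\end{proof}

\section{Extensions of \texorpdfstring{$L_{\infty}$}{L-infinity}-algebras}\label{sec:ext}

Let $\h$ be a vector space concentrated in degree $1$, regarded as an $\li$-algebra with vanishing multibrackets. Then $\h[1]$ is an ordinary vector space. By \cite[Proposition 6.1 and Definition 6.3]{MZ}, an action of a Lie algebra $\s$ on $\h[1]$ by formal vector fields vanishing at the origin determines a semidirect product
\[
\h\to\s\ltimes\h\to\s.
\]
Its $1$-bracket vanishes, and its formal Poisson structure is given by \eqref{eq:dual}. Both ends of the sequence are integrable: $\s$ by a Lie group, and $\h$ by the manifold $\h[1]$.

\begin{thm}\label{thm:lie3}
There are a three-dimensional solvable Lie algebra $\s$, a finite-dimensional abelian $\li$-algebra $\h$ concentrated in degree $1$, and a semidirect product $\g=\s\ltimes\h$ which is not realizable. In particular, $\g$ is not integrated by any Lie $n$-groupoid, local or global, for any $n$.

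Moreover, there is an integer $k$ such that the same is true of every $\li$-algebra structure on the graded vector space $\g$ whose multibrackets with at most $k+1$ entries are those of $\s\ltimes\h$.
\end{thm}
\begin{proof}
Put $\tau:=x_1+\sqrt{-1}\,x_2$. Let $\cE$ consist of the real and imaginary parts of the equations
\begin{equation}\label{eq:euler}
\partial_1h=\tilde h,\qquad \partial_2h=\sqrt{-1}\,\tilde h,\qquad \tau^2\tilde h=h-\tau
\end{equation}
for complex-valued unknowns $h,\tilde h$. Euler's series $h=\sum_{j\ge1}(j-1)!\,\tau^j$ and its derivative form a formal solution $\hat u$. There is no smooth solution near the origin. Indeed, the first two equations would make $h$ holomorphic, and the third would force its Taylor series to be Euler's series, which diverges.

By Proposition \ref{prop:action}, $\phi_{\hat u}$ is a formal action of $\s$ on $\h[1]:=\RR^{2+N}$, by vector fields vanishing at the origin. Let $\g$ be the semidirect product, so that $\pi_\g=\pi_{\hat u}$. Let $k$ be as in Theorem \ref{thm:main}, and let $u$ be a smooth map with Taylor series $\hat u$.

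Suppose that an $\li$-algebra with the same multibrackets as $\g$, up to $k+1$ entries, is realizable. By Lemma \ref{lemma:reduction}, some smooth Poisson structure has the same $k$-jet at the origin as $\pi_u$. Theorem \ref{thm:main}, with $Z=\{0\}$, then gives a smooth solution of \eqref{eq:euler}, a contradiction.
\end{proof}

In particular, the formal action $\phi_{\hat u}$ is not the Taylor series of a smooth local action, and its transformation Lie algebroid is not the Taylor series of any smooth Lie algebroid.

\begin{remark}
A finite-dimensional $\li$-algebra that is not realizable must have cohomology both in degree $1$ and in some degree $\le0$. If $H^1(\g)=0$, the minimal model has no coordinates of degree $0$, so it already is a $Q$-manifold. If $H^j(\g)=0$ for all $j\le0$, the homological vector field of the minimal model annihilates the coordinates of degree $0$. The equation $Q^2=0$ is then a finite system of polynomial equations in the coefficients of $Q$. By a theorem of Tougeron \cite{To}, every formal solution of a real-analytic system of equations is the Taylor series of a smooth solution, so $\g$ is again realizable.
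\end{remark}

\begin{remark}
Formal actions of one-dimensional Lie algebras are Taylor series of smooth actions, by Borel's lemma. The same holds for formal actions of semisimple Lie algebras that fix the origin, since they are formally linearizable \cite{Her}. See \cite{CG} for other positive results on Borel's problem for Lie algebras of vector fields. We have made no attempt to minimize the dimension of $\h$.
\end{remark}

\section{Formal Poisson structures}\label{sec:poisson}

In this section we apply the results of \S\ref{sec:normal} to other choices of the system $\cE$.

\subsection{Taylor series at a point}
For algebraic equations, formal, smooth and analytic solutions have the same finite jets, by Artin's approximation theorem. For the Jacobi identity the three classes are distinct.

\begin{thm}\label{thm:jets}
Each of the following exists, for suitable $d$ and $k$:
\begin{enumerate}
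\item a formal Poisson structure on $\RR^d$ whose $k$-jet is not the $k$-jet of any germ of smooth Poisson structure;
\item a smooth Poisson structure on $\RR^d$ whose $k$-jet at the origin is not the $k$-jet of any germ of real-analytic Poisson structure.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), take $\pi_{\hat u}$ from the proof of Theorem \ref{thm:lie3}. For (2), consider the ordinary differential equation $x^3h'+2(1+x^2)h=2$. Integration by parts shows that it has the smooth solution
\[
h(x)=\int_0^\infty\frac{e^{-\tau}}{1+x^2\tau}\,d\tau.
\]
Its only formal solution is the divergent series $\sum_j(-1)^jj!\,x^{2j}$, so it has no analytic solution near $0$. Take $\pi_u$ with $u=(h,h')$, and apply Proposition \ref{prop:action} and Theorem \ref{thm:main}(2).
\end{proof}

\subsection{Formal deformations}
In deformation quantization, a formal Poisson structure on a manifold is a series $\hat\pi=\sum_j\varepsilon^j\pi_j$ of smooth bivector fields with $[\hat\pi,\hat\pi]=0$; see \cite{K,CW}. Every smooth one-parameter family of Poisson structures gives such a series by Taylor expansion. The converse fails, even locally.

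\begin{thm}\label{thm:families}
There is a formal Poisson structure $\sum_j\varepsilon^j\pi_j$ on some $\RR^d$ which is not the Taylor series in $\varepsilon$ of a smooth family of Poisson structures on any neighborhood of the origin.
\end{thm}
\begin{proof}
We take $m=1$ and $n=3$, write $\varepsilon$ for the parameter $x_3$, and again put $\tau:=x_1+\sqrt{-1}\,x_2$. Let $\cE$ be the system
\begin{equation}\label{eq:canard}
\partial_1(\varepsilon h)=\tau h-c,\qquad \partial_1c=0,
\end{equation}
where $h$ is complex-valued and $c$ is real-valued. Define
\[
c:=e^{-1/x_2^2},\qquad h_0:=c/\tau,\qquad h_{j+1}:=(\partial_1h_j)/\tau,
\]
all extended by zero on $\{x_2=0\}$. Each $h_j$ is a constant multiple of $c\,\tau^{-2j-1}$. Since $|\tau|\ge|x_2|$, it is smooth on $\RR^2$. The pair $(\sum_j\varepsilon^jh_j,\,c)$ solves \eqref{eq:canard} as a series in $\varepsilon$. By Borel's lemma, there is a smooth map $u$ on $\RR^3$ with this Taylor series.

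The bivector field $\pi_u$ has no $\partial/\partial\varepsilon$ component, so it is a smooth family of bivector fields on $\RR^d:=\RR^2\times\RR^N\times\s^*$. Its Taylor series $\hat\pi$ in $\varepsilon$ is a formal Poisson structure, by the computation in Proposition \ref{prop:action}.

Suppose that $\hat\pi$ is the Taylor series of a smooth family of Poisson structures near the origin. Such a family is a Poisson structure on a neighborhood of the origin in $\RR^d\times\RR$. For small $\delta>0$, it agrees with $\pi_u$ to infinite order along $Z:=[-\delta,\delta]^2\times\{0\}$. By Theorem \ref{thm:main}(1), the system \eqref{eq:canard} has a smooth solution $(h,c)$ near $Z$, with $c=e^{-1/x_2^2}$ on $Z$.

Fix $x_2=\delta/2$ and a small $\varepsilon>0$. On the interval $|x_1|\le\delta$, the function $c$ is a constant $c_\varepsilon$, and
\[
\partial_1\big(\varepsilon h\,e^{-\tau^2/2\varepsilon}\big)=-c_\varepsilon\,e^{-\tau^2/2\varepsilon}.
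\]
We integrate over this interval. We have $|e^{-\tau^2/2\varepsilon}|=e^{-(x_1^2-x_2^2)/2\varepsilon}$, and $h$ stays bounded as $\varepsilon\to0$, so the boundary terms are $O(e^{-3\delta^2/8\varepsilon})$. The integral of $e^{-\tau^2/2\varepsilon}$ over $|x_1|\ge\delta$ satisfies the same bound, while its integral over all $x_1\in\RR$ is $\sqrt{2\pi\varepsilon}$. Therefore
\[
c_\varepsilon\sqrt{2\pi\varepsilon}=O\big(e^{-3\delta^2/8\varepsilon}\big).
\]
This contradicts the fact that $c_\varepsilon\to e^{-4/\delta^2}\neq0$.
\end{proof}

\begin{remark}
Equation \eqref{eq:canard} is a variant of Shishkova's example of delayed loss of stability \cite{Sh}. If formal Poisson structures are required to vanish at $\varepsilon=0$, then $\varepsilon\hat\pi$ is a counterexample, because a smooth family with this Taylor series could be divided by $\varepsilon$.
\end{remark}

\subsection{Extension of finite jets}
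Denef and Lipshitz \cite{DL} showed that the existence of power series solutions of partial differential equations is undecidable. Their argument carries over to the Jacobi identity.

\begin{thm}\label{thm:undecidable}
There is no algorithm which, given $d$, $k$ and a polynomial bivector field on $\RR^d$ of degree at most $k$ with rational coefficients, decides whether it is the $k$-jet of a formal Poisson structure.
\end{thm}
\begin{proof}
Given an integer polynomial $F$ in $n$ variables, consider, as in \cite{DL}, the equation
\[
(1-x_1)\cdots(1-x_n)\,F(x_1\partial_1,\dots,x_n\partial_n)\,h=1.
\]
A series $h=\sum_\nu h_\nu x^\nu$ solves it if and only if $F(\nu)h_\nu=1$ for all $\nu\in\NN^n$. So a formal solution exists if and only if $F$ has no zero in $\NN^n$.

Write the equation as a polynomial system, whose unknown $u$ consists of $h$ and some of its derivatives. The constructions of \S\ref{sec:config} and \S\ref{sec:action} are effective, since a weight satisfying $(*)$ can be found by enumeration. Put $k:=k_0+1$. The $k$-jet of $\pi_u$ depends only on the $k'$-jet of $h$, for a computable $k'$.

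We first check whether $F$ has a zero with $|\nu|\le k'$. If it does not, we set $h:=\sum_{|\nu|\le k'}x^\nu/F(\nu)$ and compute the $k$-jet of $\pi_u$, which has rational coefficients. By Propositions \ref{prop:action} and \ref{prop:formal}, this jet extends to a formal Poisson structure if and only if $F$ has no zero in $\NN^n$. An algorithm as in the statement would thus decide whether an integer polynomial has a zero in the natural numbers, contradicting Matiyasevich's theorem \cite{Mat}.
\end{proof}

\end{document}
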